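\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Singular Spectra and Integrable Perturbations]{Stability of Singular Spectral Types\\ under Integrable Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study half-line Schr\"odinger operators, continuum or discrete, for almost every boundary condition. Kiselev, Last, and Simon proved that local Hausdorff dimension $\alpha$ survives a perturbation $W=O(x^{-\eta})$ if $\eta>2/\alpha-1$, and that point spectrum survives superexponentially decaying $W$. We show that $W\in L^1$ preserves every dimension, and that $\int|W(x)|\ln(2+x)\,dx<\infty$ preserves both point and singular continuous spectrum. Discrete examples show that the power $1$ is optimal in both results and that $W\in L^1$ does not suffice for the second.
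\end{abstract}
\maketitle

\section{Introduction}\label{s1}

The operators considered here are
\begin{equation}
H=-\frac{d^2}{dx^2}+V(x)
\end{equation}
on $L^2(0,\infty)$ and its discrete analog
\begin{equation}
(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\end{equation}
on $\ell^2(\{1,2,\dots\})$. We identify a sequence with the step function equal to $\psi(n)$ on $(n-1,n]$, so that one notation serves both cases. All potentials are real. Discrete potentials are otherwise arbitrary. Continuum potentials are in $L^1_{\rm loc}[0,\infty)$ and have negative part obeying
\begin{equation}\label{standing}
\sup_n\int_{n-1}^nV_-(x)\,dx<\infty.
\end{equation}
Thus $H$ is in the limit point case at infinity.

Let $\rho_\theta$ be the spectral measure for the boundary condition $\psi(0)\cos\theta+\psi'(0)\sin\theta=0$, where $\psi(1)$ replaces $\psi'(0)$ in the discrete case. Write $|B|$ for the Lebesgue measure of a Borel set $B$. By spectral averaging \cite{Si},
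\begin{equation}\label{avg}
|B|=0\iff\rho_\theta(B)=0\ \text{ for a.e. }\theta.
\end{equation}
The singular part of a single $\rho_\theta$ is unstable even under rank one perturbations. Following del Rio, Simon, and Stolz \cite{DRSS} and Kiselev, Last, and Simon \cite{KLS}, we therefore work with sets of energies that describe all $\theta$ at once. Put $\|\psi\|_L^2=\int_0^L|\psi|^2$.

\smallskip
\noindent{\bf Definition.} A nonzero solution $\varphi_-$ of $H\varphi=\lambda\varphi$, $\lambda\in\mathbb R$, is \emph{subordinate} if $\|\varphi_-\|_L/\|\varphi_+\|_L\to0$ for a linearly independent solution $\varphi_+$. We take $\varphi_\pm$ real, with orthonormal initial data. The line splits into the set $\cP(V)$ where $\varphi_-$ exists and is in $L^2$, the set $\cS(V)$ where it exists and is not in $L^2$, and the set $\cL(V)$ where it does not exist. On $\cP\cup\cS$, let
\[
\beta(\lambda;V)=\liminf_{L\to\infty}\frac{\ln\|\varphi_-\|_L}{\ln\|\varphi_+\|_L},\qquad \alpha(\lambda;V)=\frac{2\beta}{1+\beta},
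\]
and put $\alpha=1$ on $\cL$. For $0<a<1$, let
\[
\Sigma_a(V)=\Big\{\lambda\in\cP\cup\cS\ \Big|\ \liminf_{L\to\infty}\|\varphi_-\|_L\big/\|\varphi_+\|_L^{a/(2-a)}=0\Big\}.
\]

For every $\theta$, the restrictions of $\rho_\theta$ to $\cP,\cS,\cL$ are its pure point, singular continuous, and absolutely continuous parts. Its restriction to $\Sigma_a$ is its $a$-singular part, that is, the part singular with respect to $a$-dimensional Hausdorff measure. See \cite{GP,KP,JL} and \cite[Theorems 1.1, 1.4]{KLS}. Since $\{\alpha<a\}\subset\Sigma_a\subset\{\alpha\le a\}$, the function $\alpha$ plays the role of a local dimension. It vanishes on $\cP$.

The problem is to decide which perturbations $W$ of a potential $V_0$ preserve these objects. Compactly supported ones do \cite{DRSS,KLS}. Trace class scattering theory gives
\begin{equation}\label{ac}
W\in L^1\ \Longrightarrow\ |\cL(V_0)\,\triangle\,\cL(V_0+W)|=0;
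\end{equation}
see \cite[Theorem 1.6]{KLS}. For singular spectrum, the hypotheses of \cite{KLS} become more restrictive as the spectrum becomes more singular. Call $\lambda\in\cS$ \emph{regular} if $\|\varphi_-\|_L\le C_\eps L^{1/2+\eps}$ for every $\eps>0$; almost every $\lambda\in\cS$ is regular \cite[Section 1]{KLS}. The main theorem of \cite{KLS}, Theorem 4.1, states (with $V_0$ bounded in the continuum case) that a regular energy with $\beta>0$ stays in $\cS$ and keeps its value of $\beta$ if
\begin{equation}\label{kls}
|W(x)|\le C(1+x)^{-\eta},\qquad \eta>\frac1\beta=\frac2\alpha-1.
\end{equation}
For dimension zero, $W$ has to decay faster than every power. To preserve $\cP$ for a general bounded $V_0$, it has to decay faster than every exponential \cite[Corollary 1.8]{KLS}.

Weaker decay is known to suffice given more information on $V_0$ or $W$. Theorem 4.5 of \cite{KLS} assumes exact power asymptotics of the solutions. Breuer and Last \cite{BL} treat independent random $W(n)$ of mean zero, and reach $\eta>1/\beta-1/2$ for certain sparse $V_0$. Bazao, Carvalho, and de Oliveira \cite{BCO} assume two-sided power bounds on all solutions, and their $\eta$ depends on those powers. Damanik, Li, You, and Zhou \cite{DLYZ} show that quasi-periodic localization survives exponentially decaying $W$ for almost every frequency.

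We prove that, up to Lebesgue null sets, which by \eqref{avg} are invisible for a.e.\ $\theta$, the decay required depends on neither $V_0$ nor the dimension. Let $w_n=\int_{n-1}^n|W|$. We begin with point spectrum.

\begin{theorem}\label{T1}
Suppose that
\begin{equation}\label{ent}
\sum_{n:\,w_n\ne0}w_n\ln(2+w_n^{-1})<\infty.
\end{equation}
Then $\cP(V_0+W)$, $\cS(V_0+W)$, $\cL(V_0+W)$ agree with $\cP(V_0)$, $\cS(V_0)$, $\cL(V_0)$, respectively, up to sets of Lebesgue measure zero.
\end{theorem}

\noindent{\it Remark.} Separating the terms with $w_n\le n^{-2}$, one sees that \eqref{ent} follows from $\int|W(x)|\ln(2+x)\,dx<\infty$. In particular, it holds if $W=O(x^{-\eta})$ for some $\eta>1$.

\smallskip
For the dimension, the hypothesis of \eqref{ac} is already enough.

\begin{theorem}\label{T2}
\begin{enumerate}
\item[(i)] If $W\in L^1$, then $\alpha(\lambda;V_0+W)=\alpha(\lambda;V_0)$ for a.e.\ $\lambda$. In particular, a.e.\ $\lambda\in\cS(V_0)$ with $\beta(\lambda;V_0)>0$ lies in $\cS(V_0+W)$ and has $\beta(\lambda;V_0+W)=\beta(\lambda;V_0)$.
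\item[(ii)] If \eqref{ent} holds, then also $|\Sigma_a(V_0)\,\triangle\,\Sigma_a(V_0+W)|=0$ for each $a\in(0,1)$.
\end{enumerate}
\end{theorem}

Combining these theorems with \eqref{avg} gives their spectral form.

\begin{corollary}
Let $B$ be a Borel set and $W\in L^1$. The statement that $\rho_\theta$ has a given exact dimension on $B$ for a.e.\ $\theta$ holds for $V_0$ if and only if it holds for $V_0+W$. Under \eqref{ent}, the same is true of being pure point, purely singular continuous, $a$-continuous, or $a$-singular on $B$.
\end{corollary}

The next two theorems, both in the discrete case, show how little room is left.

\begin{theorem}\label{T3}
In each of the following situations there are $V_0$ and $W\ge0$ such that a.e.\ $\lambda\in(-2,2)$ lies in $\cP(V_0)\cap\cS(V_0+W)$.
\begin{enumerate}
\item[(i)] A positive nonincreasing sequence $v$ with $\sum v_n=\infty$ is given, and we require $W(n)\le v_n$.
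\item[(ii)] A positive sequence $v_n\to0$ with $\sum v_n\ln(2+v_n^{-1})=\infty$ is given, and we require the nonzero values of $W$ to be bounded by distinct terms of $v$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T4}
There are $V_0$ with values in $\{0,1\}$ and $W(n)=O(n^{-1}\ln n)$ such that a.e.\ $\lambda\in(-1,1)$ lies in $\cS(V_0)\cap\cS(V_0+W)$ and has
\[
0<\beta(\lambda;V_0)<\beta(\lambda;V_0+W).
\]
\end{theorem}

\noindent{\it Remarks.} 1. By (ii), condition \eqref{ent} is optimal among hypotheses on the sizes of the values of $W$ that ignore their positions. The choice $v_n=1/(n\ln^2(n+2))$ shows that Theorem~\ref{T1} fails for $W\in\ell^1$.

2. The potentials $V_0$ in Theorem~\ref{T3} are unbounded. We do not know whether they can be taken bounded, nor whether $W=O(1/n)$ can change $\beta$ on a set of positive measure.

\smallskip
Unlike \eqref{kls}, Theorems~\ref{T1} and \ref{T2} allow a null set of exceptions, and this is unavoidable. At a prescribed regular energy, the critical power turns out to be $1/\alpha$.

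\begin{theorem}\label{T5}
Let $\lambda\in\cS(V_0)$ be regular with $\alpha=\alpha(\lambda;V_0)>0$, and let $|W(x)|\le C(1+x)^{-\eta}$ with $\eta>1/\alpha$. Then either $\lambda\in\cS(V_0+W)$ with $\beta(\lambda;V_0+W)=\beta(\lambda;V_0)$, or $\lambda\in\cL(V_0+W)$. In the discrete case, for every $\alpha\in(0,1)$, this fails for $\eta=1/\alpha$.
\end{theorem}

\noindent{\it Remark.} By \eqref{ac}, the energies in the second alternative form a null subset of $\cL(V_0+W)$. They carry no spectral weight for $V_0+W$, whatever the boundary condition.

\smallskip
The method of \cite{KLS} is variation of parameters at a fixed real energy. We instead compare the imaginary parts of the two Weyl functions at complex energy. In Section~\ref{s2}, the logarithm of their ratio is bounded by an integral of $|W|$ against a maximal function of the diagonal Green's function. That maximal function is in weak $L^1$ in the energy, uniformly in position, however fast the solutions grow. Sections~\ref{s3} and \ref{s4} deduce Theorems~\ref{T1} and \ref{T2}. Section~\ref{s5} contains the examples, and the Appendix proves Theorem~\ref{T5}.

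Several ingredients are borrowed. The choice of scale in Lemma~\ref{key} is modeled on \cite{JL,KKL}. Weak $L^1$ bounds on Green's functions are familiar from localization theory \cite{AM}, and \eqref{ent} is the condition of Stein and Weiss \cite{StW} for summing weak $L^1$ functions. Almost everywhere convergence of series of resonant terms is central to Howland's theory of dense point spectra \cite{Ho}. Decoupling by high barriers, used in Section~\ref{s5}, is due to Simon and Spencer \cite{SS}.

\section{A Perturbation Inequality}\label{s2}

In Sections~\ref{s2}--\ref{s4}, $W\in L^1$ is fixed and all potentials obey $|V-V_0|\le|W|$. Constants are uniform over such $V$. We write $z=\lambda+i\eps$ with $\eps>0$, and $V_n=V_0+W\chi_{(0,n]}$.

Let $G(z)$ be the resolvent with Dirichlet boundary condition, and $m(z)=m(z;V)$ the Weyl function. Let $u$ be the Dirichlet solution and $f$ the $L^2$ solution of $H\psi=z\psi$. We normalize them by $u'(0)=f(0)=1$, so that $f'(0)=m$, or in the discrete case by $u(1)=-f(0)=1$, so that $f(1)=m$. With $\rho$ the Dirichlet spectral measure, one has the standard formulas
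\begin{gather}
G(x,y;z)=u(\min(x,y))\,f(\max(x,y))=\int\frac{u(x,E)u(y,E)}{E-z}\,d\rho(E),\label{green}\\
\frac{\Ima m(z)}{\eps}=\|f\|^2=\int\frac{d\rho(E)}{|E-z|^2},\qquad \frac{\Ima G(y,y;z)}{\eps}=\|G(\cdot,y;z)\|^2.\label{norms}
\end{gather}
The measures $d\mu_y(E)=u(y,E)^2d\rho(E)$ obey
\begin{equation}\label{mass}
\sup_y\int\frac{d\mu_y(E)}{1+|E|}\le C.
\end{equation}
Indeed, in the discrete case they are probability measures. In the continuum, \eqref{standing} gives a $c$ such that the form of $H+c$ dominates $\frac12(\|\psi'\|^2+\|\psi\|^2)$. This in turn dominates $\frac12|\psi(y)|^2$, so $G(y,y;-c)\le2$. By \eqref{mass}, for fixed $z$ both $|G(x,y;z)|$ and $\|G(\cdot,y;z)\|$ are bounded in $x,y$.

Define
\begin{equation}\label{M}
M(y,z)=\sup_{\delta\ge\eps}|G(y,y;\lambda+i\delta)|\le\int\frac{d\mu_y(E)}{|E-z|}.
\end{equation}
Theorems~\ref{T1} and \ref{T2} rest on the following estimate.

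\begin{lemma}\label{key}
For all $y$ and $z$,
\[
|f(y)|\,\|G(\cdot,y;z)\|\le23\,M(y,z)\,\|f\|.
\]
\end{lemma}

\begin{proof}
Put $\gamma=G(\cdot,y;z)$ and $Z=|f(y)|\,\|\gamma\|/\|f\|$. We may assume $Z>4|G(y,y;z)|$. With $\chi=\chi_{(0,y]}$, split $\gamma$ into $\gamma_1=\chi\gamma=f(y)\chi u$ and $\gamma_2=u(y)(1-\chi)f$. Then
\[
\|\gamma_2\|\le|u(y)|\,\|f\|=\frac{|G(y,y;z)|}{Z}\|\gamma\|\le\tfrac14\|\gamma\|.
\]
By \eqref{green}, the Hilbert--Schmidt norm of $G(z)\chi$ is at most
\[
\sqrt2\,\|u\|_y\|f\|=\sqrt2\,\frac{\|\gamma_1\|\,\|f\|}{|f(y)|}\le\frac{\sqrt2\,\|\gamma\|^2}{Z}.
\]
Choose $\ell=Z/(4\sqrt2\,\|\gamma\|^2)$ and $z'=z+i\ell$. The spectral theorem gives
\[
\ell\|G(z')\gamma_1\|\le\ell\|G(z)\gamma_1\|\le\tfrac14\|\gamma\|,\qquad \ell\|G(z')\gamma_2\|\le\|\gamma_2\|\le\tfrac14\|\gamma\|.
\]
Hence $G(\cdot,y;z')=\gamma+i\ell G(z')\gamma$ has norm at least $\frac12\|\gamma\|$. By \eqref{norms},
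\[
M(y,z)\ge\Ima G(y,y;z')\ge\tfrac14\ell\|\gamma\|^2=\frac{Z}{16\sqrt2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{P}
Let $U\in L^1$, and let the subscript $t$ refer to the potential $V+tU$. Then
\[
\bigg|\ln\frac{\Ima m(z;V+U)}{\Ima m(z;V)}\bigg|\le46\int_0^1\!\!\int_0^\infty|U(y)|\,M_t(y,z)\,dy\,dt.
\]
\end{proposition}

\begin{proof}
Each $f_t$ is bounded, being a multiple of $G_t(\cdot,1;z)$ on $[1,\infty)$. We have
\[
f_s-f_t=(t-s)\int G_t(\cdot,y;z)\,U(y)f_s(y)\,dy,
\]
because both sides are in $L^2$, vanish at $0$, and solve $(H_t-z)\psi=(t-s)Uf_s$. As $G_t$ is a bounded kernel, $t\mapsto f_t$ is continuous in $L^\infty$. As $\|G_t(\cdot,y;z)\|$ is bounded, it is then Lipschitz and differentiable in $L^2$, and
\[
\|\partial_tf_t\|\le\int|U(y)|\,|f_t(y)|\,\|G_t(\cdot,y;z)\|\,dy\le23\|f_t\|\int|U(y)|M_t(y,z)\,dy.
\]
Integrate the resulting bound for $\partial_t\ln\|f_t\|^2$ and use \eqref{norms}.
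\end{proof}

We will apply this to the tail of $W$. The remaining part is covered by the next lemma.

\begin{lemma}\label{compact}
For each $n$ and a.e.\ $\lambda$, the ratio $\Ima m(z;V_n)/\Ima m(z;V_0)$ has a limit in $(0,\infty)$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
Let $\tilde f$ and $f$ belong to $V_n$ and $V_0$, so that $\tilde f=c(z)f$ on $(n,\infty)$. For a.e.\ $\lambda$, both Weyl functions have finite boundary values. Then $\tilde f$ and $f$ converge locally uniformly to nonzero solutions, and $c(z)\to c\ne0$. Moreover,
\[
\|\tilde f\|^2-|c(z)|^2\|f\|^2=\|\tilde f\|_n^2-|c(z)|^2\|f\|_n^2
\]
stays bounded. By \eqref{norms}, $\|f\|$ and $\|\tilde f\|$ increase as $\eps\downarrow0$. So either both have finite positive limits, or both diverge and their ratio tends to $|c|$.
\end{proof}

\section{Stability of Point Spectra}\label{s3}

Theorem~\ref{T1} is a consequence of the following statement about Weyl functions.

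\begin{theorem}\label{T31}
If \eqref{ent} holds, then for a.e.\ $\lambda$,
\[
\lim_{\eps\downarrow0}\frac{\Ima m(\lambda+i\eps;V_0+W)}{\Ima m(\lambda+i\eps;V_0)}\quad\text{exists and lies in }(0,\infty).
\]
\end{theorem}

We use the classical weak type inequality (see \cite[Chapter III]{Ga}): for a finite signed measure $\sigma$,
\begin{equation}\label{weak}
\bigg|\bigg\{\lambda\ \bigg|\ \sup_{\eps>0}\bigg|\int\frac{d\sigma(E)}{E-\lambda-i\eps}\bigg|>\tau\bigg\}\bigg|\le\frac{C\|\sigma\|}{\tau}.
\end{equation}
Let $\Gamma_n(\lambda;V)$ be the supremum of $|G(x,y;\lambda+i\eps)|$ over $\eps>0$ and $x,y\in(n-1,n]$.

\begin{lemma}\label{Lweak}
For a bounded interval $I$, we have $|\{\lambda\in I\mid\Gamma_n(\lambda;V)>\tau\}|\le C_I/\tau$, uniformly in $n$ and $V$.
\end{lemma}

\begin{proof}
For fixed $x,y$, the measure in \eqref{green} is dominated in absolute value by $\mu_x+\mu_y$. By \eqref{mass}, its part within distance $1$ of $I$ has bounded variation norm, and the rest contributes a bounded amount to $G$. So \eqref{weak} gives the required bound for $\sup_\eps|G(x,y;z)|$. This settles the discrete case.

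In the continuum, divide $[n-1,n]$ into a bounded number of intervals $J$ with $|J|\int_J(V_-+|\lambda|)\le\frac12$ for all $\lambda\in I$. The function $g=|G(\cdot,y;z)|$ obeys Kato's inequality $-g''\le(V_-+|\lambda|)g+\delta_y$. The Dirichlet Green's function of $-d^2/dx^2$ on $J$ lies between $0$ and $|J|$. Therefore
\[
\sup_Jg\le\max_{\partial J}g+\tfrac12\sup_Jg+|J|.
\]
Applying this in each variable gives $\Gamma_n\le6+4\max_{x,y}\sup_\eps|G(x,y;z)|$, where $x,y$ run over the division points. Now use the first paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T31}]
We switch on $W$ one unit interval at a time. Put $\Gamma_n=\Gamma_n(\lambda;V_{n-1})$. By Lemma~\ref{Lweak},
\[
\int_I\min(1,w_n\Gamma_n)\,d\lambda\le\int_0^1\min\Big(|I|,\frac{C_Iw_n}{\tau}\Big)\,d\tau\le C_I'\,w_n\ln(2+w_n^{-1}).
\]
Hence $\sum w_n\Gamma_n<\infty$ for a.e.\ $\lambda$. Fix such a $\lambda$ at which Lemma~\ref{compact} applies for all $n$, and take $n$ so large that $w_n\Gamma_n\le\frac12$.

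Let $G_t$ belong to $V_{n-1}+tW\chi_{(n-1,n]}$, $0\le t\le1$. The identity
\[
G_t(x,y)=G_0(x,y)-t\int_{n-1}^nG_0(x,x')W(x')G_t(x',y)\,dx'
\]
shows that $|G_t(x,y;\lambda+i\eps)|\le2\Gamma_n$ for $x,y\in(n-1,n]$ and all $\eps>0$. Proposition~\ref{P} gives
\[
\sup_{\eps>0}\bigg|\ln\frac{\Ima m(z;V_n)}{\Ima m(z;V_{n-1})}\bigg|\le92\,w_n\Gamma_n.
\]
For fixed $z$, the same proposition gives $\Ima m(z;V_n)\to\Ima m(z;V_0+W)$. Thus the functions $\ln[\Ima m(z;V_n)/\Ima m(z;V_0)]$ converge uniformly in $\eps$ to the logarithm of the ratio in the theorem. Each of them has a finite limit as $\eps\downarrow0$, so their uniform limit has one too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
For a.e.\ $\lambda$, the limit $m(\lambda+i0)$ exists and is finite. At such a point, $\lambda\in\cL$ if and only if $\Ima m(\lambda+i0)>0$, and otherwise $f(\cdot,\lambda+i0)$ is subordinate \cite{GP,KP}. Also, $\lambda\in\cP$ if and only if $\eps^{-1}\Ima m(\lambda+i\eps)$ stays bounded \cite{SW,Si}. By Theorem~\ref{T31}, both criteria are the same for $V_0$ and $V_0+W$ at a.e.\ $\lambda$.
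\end{proof}

\section{Stability of Hausdorff Dimension}\label{s4}

For $W$ merely integrable, the ratio in Theorem~\ref{T31} can be unbounded, but it cannot grow like a power.

\begin{theorem}\label{T41}
If $W\in L^1$, then for a.e.\ $\lambda$,
\[
\kappa(\lambda):=\limsup_{\eps\downarrow0}\frac1{\ln(1/\eps)}\bigg|\ln\frac{\Ima m(\lambda+i\eps;V_0+W)}{\Ima m(\lambda+i\eps;V_0)}\bigg|=0.
\]
\end{theorem}

\begin{proof}
By Lemma~\ref{compact}, replacing the denominator by $\Ima m(z;V_n)$ changes $\kappa$ only on a null set. Let $U=W\chi_{(n,\infty)}$, let $\mu_{y,t}$ belong to $V_n+tU$, and define the measure
\[
\nu=\int_0^1\!\!\int_0^\infty|U(y)|\,\mu_{y,t}\,dy\,dt.
\]
By \eqref{mass}, $\int(1+|E|)^{-1}d\nu\le C\|U\|_1$. By Proposition~\ref{P} and \eqref{M},
\[
\bigg|\ln\frac{\Ima m(z;V_0+W)}{\Ima m(z;V_n)}\bigg|\le46\int\frac{d\nu(E)}{|E-z|}.
\]
For a.e.\ $\lambda$, we have $\nu([\lambda-r,\lambda+r])/2r\to\nu'(\lambda)<\infty$ as $r\downarrow0$. At such a point, integration by parts shows that the last integral is $(2\nu'(\lambda)+o(1))\ln(1/\eps)$. So $\kappa\le92\nu'$ a.e., and for every bounded interval $I$,
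\[
\int_I\kappa\,d\lambda\le92\,\nu(I)\le C_I\int_n^\infty|W|.
\]
Let $n\to\infty$.
\end{proof}

It remains to express $\alpha$ and $\Sigma_a$ through $\Ima m$ alone.

\begin{lemma}\label{dict}
Let $0<a<1$. For a.e.\ $\lambda$,
\begin{gather}
\alpha(\lambda)=1-\limsup_{\eps\downarrow0}\frac{\ln\Ima m(\lambda+i\eps)}{\ln\eps},\label{alpha}\\
\lambda\in\Sigma_a\iff\liminf_{\eps\downarrow0}\eps^{a-1}\Ima m(\lambda+i\eps)=0.\label{sigma}
\end{gather}
\end{lemma}

\begin{proof}
Both claims are clear a.e.\ on $\cL$, so suppose that $m(\lambda+i0)$ is real. Put $\Delta(\lambda,\eps)=|m(\lambda+i\eps)-m(\lambda+i0)|$, and note that $\Ima m\le\Delta$.

Let $m_\theta$ be the Weyl function for the boundary condition obeyed by $\varphi_-$, and define $L$ by $\|\varphi_-\|_L\|\varphi_+\|_L=1/(2\eps)$. The Jitomirskaya--Last inequality \cite[Theorem 1.1]{JL} states that $|m_\theta(z)|\,\|\varphi_-\|_L/\|\varphi_+\|_L$ lies between two positive constants. Since $m_\theta$ is a M\"obius transform of $m$ with pole at $m(\lambda+i0)$, as $\eps\downarrow0$ we get
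\[
\Delta\asymp\frac{\|\varphi_-\|_L}{\|\varphi_+\|_L},\qquad \eps^{a-1}\Delta\asymp\frac{\|\varphi_-\|_L^{2-a}}{\|\varphi_+\|_L^{a}}.
\]
Thus \eqref{alpha} and \eqref{sigma} hold with $\Delta$ in place of $\Ima m$.

To compare the two, let $J$ be an interval with center $\lambda_J$, let $z_J=\lambda_J+i|J|$, and put $F=(m-\Rea m(z_J))/\Ima m(z_J)$. The positive harmonic function $\Rea\sqrt{-iF}$ equals $1$ at $z_J$ and dominates $|F/2|^{1/2}$. Hence $\int_J|F(\lambda+i0)|^{1/2}d\lambda\le C|J|$. By the Schwarz--Pick lemma, for $\lambda\in J$ and $|J|/2\le\eps\le|J|$, the value $F(\lambda+i\eps)$ stays in a fixed compact subset of the upper half-plane. So for $\tau\ge1$ and all such $\eps$,
\begin{equation}\label{local}
\Delta(\lambda,\eps)\le C\tau\Ima m(z_J)\le C'\tau\Ima m(\lambda+i\eps),
\end{equation}
except for $\lambda$ in a subset of $J$ of measure at most $C\tau^{-1/2}|J|$.

Apply this to dyadic intervals of length $2^{-k}$ with $\tau=k^4$. By the Borel--Cantelli lemma, $\Delta=O(|\ln\eps|^4\Ima m)$ for a.e.\ $\lambda$. This proves \eqref{alpha}.

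For \eqref{sigma}, let $X_c$ be the set of $\lambda$ with $\Delta(\lambda,\eps)\ge c\eps^{1-a}$ for all $\eps<c$, and let $\lambda_0$ be a density point of $X_c$. Fix $\tau$ so that the exceptional set in \eqref{local} fills at most half of $J$. Every short interval $J$ centered at $\lambda_0$ then contains a point of $X_c$ at which \eqref{local} holds. Taking $\eps=|J|$ gives $\Ima m(\lambda_0+i\eps)\ge c\eps^{1-a}/(C\tau)$ for all small $\eps$. As $c>0$ is arbitrary, \eqref{sigma} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Theorem~\ref{T41} and \eqref{alpha} show that $\alpha$ is preserved a.e. The rest of (i) follows from \eqref{ac} and the fact that $\alpha=0$ on $\cP$. Part (ii) follows from Theorem~\ref{T31} and \eqref{sigma}.
\end{proof}

\section{Examples}\label{s5}

This section deals with the discrete case. We write $\lambda=2\cos k$, $0<k<\pi$, and $f=f(\cdot,\lambda+i0)$.

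For Theorem~\ref{T3}, we place barriers $V(b_j)=B_j:=4^j$ at sites $b_1<b_2<\cdots$, and put $b_0=0$. The sites strictly between $b_{j-1}$ and $b_j$ form a nonempty \emph{cell} $\Lambda_j$. Each cell is either \emph{short}, consisting of one site with any value of the potential, or \emph{long}, with any number of sites and $V=0$. With $H_j$ the restriction of $H$ to $\Lambda_j$, set
\[
d_j(\lambda)=\det(\lambda-H_j),\qquad t_j(\lambda)=\frac{\#\Lambda_j}{(B_1\cdots B_{j-1})^2\,(d_1\cdots d_j)^2}.
\]

\begin{lemma}\label{cells}
Almost every $\lambda\in(-2,2)$ lies in $\cP$ if the sum of $t_j(\lambda)$ over the long cells converges, and in $\cS$ otherwise.
\end{lemma}

\begin{proof}
Let $r_j$ be the last diagonal entry of $(H_j-\lambda)^{-1}$; the off-diagonal corner entry is $\pm1/d_j$. Let $m_j$ be the boundary value of the Weyl function of the half-line starting at $b_j+1$. By \eqref{weak} and Borel--Cantelli, for a.e.\ $\lambda$ the numbers $r_j,m_j,1/d_j$ are all finite, and they are bounded by $2^j$ for large $j$. We have
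\[
f(b_j+1)=-m_jf(b_j),\qquad f(b_j-1)=-r_jf(b_j)\pm f(b_{j-1})/d_j.
\]
The equation at $b_j$ therefore gives
\begin{gather*}
(B_j-\lambda-m_j-r_j)f(b_j)=\mp f(b_{j-1})/d_j,\\
f(b_j-1)=-(B_j-\lambda-m_j)f(b_j).
\end{gather*}
Since $f(0)\ne0$ and $\prod(1+O(2^{-j}))$ converges, for large $j$ we have
\[
|f(b_j)|\asymp\prod_{i\le j}|B_id_i|^{-1},\qquad |f(b_j-1)|^2\asymp B_j^2|f(b_j)|^2\asymp t_j/\#\Lambda_j.
\]
Free transfer matrices are bounded, so for either kind of cell
\[
\sum_{b_{j-1}<n\le b_j}|f(n)|^2\asymp t_j.
\]
Also $t_j/\#\Lambda_j\le C\,16^j\prod_{i\le j}4^{-i}$ is summable. Thus the short cells contribute a finite amount to $\|f\|^2$. Moreover, $f(b_j-1)$ and $f(b_j)$ tend to zero. So the Wronskian of $f$ and $\bar f$ vanishes, $m(\lambda+i0)$ is real, and $f$ is subordinate.
\end{proof}

The next lemma uses Bernstein--Szeg\H{o} polynomials to give $f$ a prescribed amount of mass at prescribed energies.

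\begin{lemma}\label{insert}
Suppose that finitely many cells have been chosen. Let $A\subset(-2,2)$ be an interval and $s,\delta\in(0,1)$. One can append finitely many short cells, followed by a long cell $\Lambda_j$, so that
\[
s^5\chi_A\le t_j\le4s\chi_A+\delta
\]
on $(-2,2)$, outside a set of measure at most $2s|A|+\delta$.
\end{lemma}

\begin{proof}
Let $D$ be the product of the $d_i$ chosen so far. Let $g=s^5$ on $A$ and $g=\frac14\delta(\delta/30)^4$ elsewhere. By the Weierstrass theorem, there is a polynomial $p$, positive on $[-2,2]$, with
\[
g\le\frac{\sin^2k}{D^2p}\le2g
\]
outside a set of measure $\delta/3$. By the Fej\'er--Riesz theorem, $p(\lambda)=|q(e^{ik})|^2$ for a real polynomial $q$ with $q(0)>0$ and no zeros in the closed unit disk. Its continuous argument $\vartheta(k)=\arg q(e^{ik})$ vanishes at $0$ and $\pi$. For $n>\deg q$,
\[
\frac2{q(0)}\Rea\big[e^{ink}q(e^{-ik})\big]=\frac{2\sqrt p}{q(0)}\cos(nk-\vartheta(k))
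\]
is a monic polynomial in $\lambda$ of degree $n$ with $n$ real zeros. Append $n$ short cells with these zeros as potential values. Then append a long cell $\Lambda_j$ with $N=\lceil4q(0)^{-2}(B_1\cdots B_{j-1})^2\rceil$ sites, so that $d_j=\sin((N+1)k)/\sin k$. For large $n$, off the exceptional set above,
\[
g\le t_j\le\frac{4g}{\cos^2(nk-\vartheta(k))\,\sin^2((N+1)k)}.
\]
As $n\to\infty$, also $N\to\infty$, and each of the two phases becomes equidistributed on any fixed interval. So the fraction of the interval on which $|\cos|<s'$, or on which $|\sin|<s'$, tends to $\frac2\pi\arcsin s'\le s'$. Use this on $A$ with $s'=s$ and on $(-2,2)$ with $s'=\delta/30$, and take $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
The two potentials have the same cells. They differ only on certain \emph{active} short cells, where $V_0=E-\omega$ and $W=\omega>0$. Write $t_j$ and $\tilde t_j$ for the functions belonging to $V_0$ and $V_0+W$. For a long cell,
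\[
\frac{\tilde t_j}{t_j}=\prod\Big(1+\frac{\omega}{\lambda-E}\Big)^2,
\]
where the product is over the preceding active cells.

The construction proceeds in stages $p=1,2,\dots$. At the start of stage $p$, the product over the existing active cells is a nonzero rational function. It is therefore at least some $c_p>0$ outside a set of measure $2^{-p}$. We will choose $E_1\le\dots\le E_r<2$, with $E_1\le-2$, and $\omega_i>0$ so that
\begin{equation}\label{gain}
\prod_{i:\,E_i<\lambda}\Big(1+\frac{\omega_i}{\lambda-E_i}\Big)^2\ge\frac{2^{5p}}{c_p}\qquad\text{for all }\lambda\in(-2,2).
\end{equation}
Put $E_{r+1}=2$ and $A_i=(E_i,E_{i+1})\cap(-2,2)$. Append the $r$ active cells in order. After the $i$th, if $A_i\ne\emptyset$, apply Lemma~\ref{insert} to $V_0$ with $A=A_i$, $s=2^{-p}$, and $\delta=2^{-p}/r$.

Outside a set of measure $10\cdot2^{-p}$, the long cells of this stage have $\sum t_j\le5\cdot2^{-p}$. On the other hand, off the same set, for $\lambda\in A_i$ the long cell attached to $A_i$ has $\tilde t_j\ge1$ by \eqref{gain}. Borel--Cantelli and Lemma~\ref{cells} give the conclusion. It remains to arrange \eqref{gain}.

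In case (i), take all $E_i=-2$. The active cells then occupy sites $n_0+2i$, and we set $\omega_i=v_{n_0+2i}$. By monotonicity $\sum_iv_{n_0+2i}=\infty$, so \eqref{gain} holds for large $r$.

In case (ii), for $l\ge1$ let $K_l$ be the smaller of $2^l$ and the number of terms $v_n\in(2^{-l},2^{1-l}]$. Then
\begin{equation}\label{div}
\sum_{l:\,K_l\ge1}2^{-l}K_l\ln K_l=\infty.
\end{equation}
This is clear if $K_l=2^l$ infinitely often. Otherwise the hypothesis gives $\sum l2^{-l}K_l=\infty$, and the terms with $K_l\le2^{l/2}$ contribute only a finite amount to that sum.

To level $l$ assign the $K_l$ points $E=-3+5i/K_l$, $0\le i<K_l$, each with $\omega=2^{-l}$. Any $\lambda\in(-2,2)$ has at least $K_l/5$ of these points to its left, the $i$th nearest being within $5i/K_l$. So this level contributes at least
\[
\sum_{1\le i\le\lceil K_l/5\rceil}\ln\Big(1+\frac{2^{-l}K_l}{5i}\Big)\ge\tfrac1{50}2^{-l}K_l\ln K_l
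\]
to the logarithm of the product in \eqref{gain}. By \eqref{div}, finitely many previously unused levels suffice at each stage.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $K_j=j!$, $\ell_j=2^{K_j}$, and $N_j=2K_j\ell_j$. Divide $(N_j,2N_j]$ into $2K_j$ periods of length $\ell_j$. Let $V_0=1$ at the last site of each period, and let $W=1/\ell_j$ on the last $K_j$ periods. Both vanish elsewhere. Then $W(n)=O(n^{-1}\ln n)$.

Both potentials have the whole-line potential $\delta_0$ as a right limit. Its Green's function $G(0,0;\lambda+i0)=(1-i\sqrt{4-\lambda^2})^{-1}$ has nonzero real part on $(-2,2)$. By Remling's theorem \cite[Theorem 1.4]{Re}, right limits of a bounded potential are reflectionless on $\cL$, so this real part vanishes a.e.\ on $\cL$. Hence $|\cL\cap(-1,1)|=0$ for both potentials.

Fix $\lambda\in(-1,1)$. Let $\gamma(\phi)$ be the logarithm of the spectral radius of a unimodular matrix with trace $2\cos\phi-\sin\phi/\sin k$. This function is continuous, nonnegative, and $\pi$-periodic, and it has a positive maximum at a single point modulo $\pi$. The transfer matrix over an unperturbed period has this trace with $\phi=\ell_jk$. Over a perturbed period it has, up to $o(1)$, this trace with $\phi=\ell_jk+\sigma$, where $\sigma=1/(2\sin k)\in(0,\pi)$. Thus
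\[
a_1:=\max_\phi\frac{\gamma(\phi)+\gamma(\phi+\sigma)}{\ln2}<a_0:=\max_\phi\frac{2\gamma(\phi)}{\ln2}.
\]

Let $T(n)$ be the transfer matrix from $0$ to $n$. The one-period matrices $A$ are bounded, so $\|A^r\|\le Cr\,(\text{spectral radius of }A)^r$. Also, $\ln N_j\sim K_j\ln2$ and $\sum_{i<j}K_i=o(K_j)$. Consequently,
\[
\max_{n\le N_j}\|T(n)\|=N_j^{o(1)},\qquad \max_{n\le N_{j+1}}\|T(n)\|\le N_j^{a+o(1)},
\]
where $a=a_0$ for $V_0$ and $a=a_1$ for $V_0+W$. For $L=N_j^x\in[N_j,N_{j+1}]$, every nonzero solution therefore obeys
\[
\max(1,x-2a)-o(1)\le\frac{2\ln\|\psi\|_L}{\ln N_j}\le x+2a+o(1).
\]
So there is no $\ell^2$ solution. Minimizing the quotient of the two bounds over $x\ge1$ gives $\beta\ge1/(1+4a)$.

It remains to show that $\beta(\lambda;V_0)\le1/(1+4a_0)$ a.e. By Weyl's theorem, $\ell_jk$ is dense modulo $\pi$ for a.e.\ $k$. So $\|T(2N_j)\|\ge N_j^{a_0-o(1)}$ along a subsequence. Let $u_j$ and $f_j$ be the vectors of values of $u$ and $f$ at the sites $2N_j$, $2N_j+1$. The entries of $f_j$ are values of the Green's function. So are the products of an entry of $u_j$ with one of $f_j$, up to the Wronskian $\pm1$. By \eqref{weak} and Borel--Cantelli, $\|f_j\|+\|u_j\|\|f_j\|=O(j^2)$ for a.e.\ $\lambda$. Along the subsequence, this forces
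\[
\|u_j\|\ge N_j^{a_0-o(1)},\qquad\|f_j\|\le N_j^{-a_0+o(1)}.
\]
At a regular energy, $\|f\|_{2N_j}\le N_j^{1/2+o(1)}$. For large $j$, the potential vanishes between $2N_j$ and $L=N_j^{1+2a_0}$. Hence $\|f\|_L\le N_j^{1/2+o(1)}$ and $\|u\|_L\ge N_j^{1/2+2a_0-o(1)}$, which is the required bound.
\end{proof}

\section{Appendix: Individual Energies}\label{s6}

Here we return to the method of \cite{KLS}, with a weight adapted to the solutions. We use their Theorem 2.2 with $f_+=F$ and $f_-=1/F$, together with their variation of parameters. It states that if $F>0$ is nondecreasing and
\begin{equation}\label{lev}
g:=|W|\,(F\varphi_-^2+F^{-1}\varphi_+^2)\quad\text{is integrable at infinity},
\end{equation}
then the perturbed equation has solutions
\begin{equation}\label{sol}
\psi_-=(1+o(1))\varphi_-+o(1/F)\varphi_+,\qquad\psi_+=(1+o(1))\varphi_++o(F)\varphi_-.
\end{equation}
In the discrete case, $F$ is evaluated at integers. The last coefficient in \eqref{sol} then changes by $O(g(n)F(n))$ from $n$ to $n+1$. So if $F\to\infty$, its value at $n$ is even $o(F(n-1))$.

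\begin{proof}[Proof of Theorem~\ref{T5}]
Write $\Phi_\pm(L)=\|\varphi_\pm\|_L$ and
\[
R(L)=\max_{2\le x\le L}\Phi_+(x)/\Phi_-(x),
\]
so that $R\to\infty$. By the definition of $\beta$, we have $R\le C_\eps\Phi_-^{1/\beta-1+\eps}$ for all $\eps>0$. Choose $b$ and $\delta>0$ with $1/\alpha<b<b+\delta<\eta$. Since $1/\alpha=\frac12(1+1/\beta)$, regularity gives $R\Phi_-^2\le CL^b$. Using $\int_2^L\varphi_+^2/\Phi_+\le2\Phi_+(L)$, we get for integer $L$
\[
\int_2^L(R\varphi_-^2+R^{-1}\varphi_+^2)\le R\Phi_-^2+2\Phi_-\Phi_+\le3R\Phi_-^2\le CL^b.
\]
Summing over dyadic intervals shows that \eqref{lev} holds both for $F=x^\delta R$ and for $F=R$.

Take $\psi_-$ from the first choice. Since $\int_2^L\varphi_+^2/\Phi_+^2=2\ln\Phi_+(L)+O(1)=O(\ln L)$,
\[
\int_2^L\frac{\varphi_+^2}{F^2}\le\Phi_-(L)^2\int_2^\infty x^{-2\delta}\frac{\varphi_+^2}{\Phi_+^2}\le C\Phi_-(L)^2.
\]
As $\Phi_-\to\infty$, \eqref{sol} gives $\|\psi_-\|_L/\Phi_-(L)\to1$. Take $\psi_+$ from the second choice. Then
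\begin{equation}\label{plus}
\|\psi_+-\varphi_+\|_L=o\big(R(L)\Phi_-(L)\big).
\end{equation}

Call $L$ a \emph{record} if $R(L)=\Phi_+(L)/\Phi_-(L)$. Along records, $\|\psi_+\|_L/\Phi_+(L)\to1$, and so $\|\psi_+\|_L/\|\psi_-\|_L\to\infty$. It follows that no nonzero solution is in $L^2$, and that only multiples of $\psi_-$ can be subordinate. Suppose that $\psi_-$ is subordinate, so that $\lambda\in\cS(V_0+W)$.

By \eqref{plus}, $\|\psi_+\|_L\le C_\eps\Phi_-(L)^{1/\beta+\eps}$, whence $\beta(\lambda;V_0+W)\ge\beta$. Conversely, given large $L$, let $L'\le L$ be a record with $R(L')=R(L)$. Then $L'\to\infty$ with $L$, and
\[
\frac{\ln\Phi_+(L')}{\ln\Phi_-(L')}=1+\frac{\ln R(L)}{\ln\Phi_-(L')}\ge\frac{\ln\Phi_+(L)}{\ln\Phi_-(L)}.
\]
So the lower limit defining $\beta$ is attained along records, and $\beta(\lambda;V_0+W)\le\beta$.

For sharpness, take $\lambda=0$ in the discrete case, and write $\psi(2j)=(-1)^je_j$, $\psi(2j+1)=(-1)^jo_j$. The equation becomes
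\[
o_j-o_{j-1}=-V(2j)e_j,\qquad e_{j+1}-e_j=V(2j+1)o_j.
\]
Let $p>0$, $V_0(2j)=-j^{p-1}$, and $V_0=0$ at odd sites. One solution has $e_j=0$, $o_j=1$, and another has $e_j=1$, $o_j\sim j^p/p$. So $0\in\cS(V_0)$ is regular, with $\beta=1/(2p+1)$ and $1/\alpha=p+1$.

Now put $o_j=1/(j+1)$ for $j\ge0$, $e_j=-j^{-p}/(j+1)$ for $j\ge1$, and $e_0=e_1$. This is an $\ell^2$ solution for $V_0+W$, where $W$ vanishes at even sites and
\[
W(2j+1)=(j+1)(e_{j+1}-e_j)=O(j^{-p-1}).
\]
Thus $0\in\cP(V_0+W)$.
\end{proof}

\end{document}
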